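# Idempotent shadows and the primariness of hyperfinite $L_p$-spaces, the CAR algebra and the disc algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the noncommutative $L_p$-spaces of the hyperfinite factors of type $\mathrm{II}_1$ and $\mathrm{II}_\infty$ are primary for $1\le p<\infty$, and that the CAR algebra is primary. The proof uses an idempotent version of the shadow operators with which A. Acuaviva and P. Acuaviva proved that $L_p(L_1)$ is primary. The same method handles mixed-norm spaces with any number of variables. A related localisation argument shows that the disc algebra and $L_1/H^1_0$ are primary.

## 1. Introduction

A Banach space $X$ is *primary* if $X=Y\oplus Z$ implies $Y\cong X$ or $Z\cong X$. It has the *uniform primary factorisation property* (UPFP) if, for every $T\in\mathcal B(X)$, the identity factors through $T$ or $I-T$, with a constant independent of $T$. The problem of deciding which classical spaces are primary goes back to Lindenstrauss [Li]. The best previous results in the directions considered here are the following.

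* **Noncommutative spaces.** The Schatten classes are primary (Arazy [Ar]), as are $K(\ell_2)$ (Arias [As]) and $B(\ell_2)$ (Blower [Bl]). These results concern type I algebras. For $p\ne2$, the $L_p$-spaces of the two hyperfinite type II factors are isomorphic neither to each other, nor to $L_p$, nor to the Schatten class [HRS].
* **Mixed norms.** Capon [Ca] treated $L_p(L_q)$ for $1<p,q<\infty$. Lechner, Motakis, Müller and Schlumprecht [LMMS] treated $L_1(L_p)$. Acuaviva and Acuaviva [AA, Problem 5] treated $L_p(L_1)$.
* **Analytic functions.** Bourgain [Bo] proved that $H^\infty$ is primary, and Müller [Mu] did so for $H^1$ and BMO.

Scalars are complex, and $\mathcal R$ denotes the hyperfinite $\mathrm{II}_1$ factor.

**Theorem 1.** *Each of the following spaces has the UPFP and is primary:*

* *(a) $L_p(\mathcal R)$ and $L_p(B(\ell_2)\bar\otimes\mathcal R)$, for $1\le p<\infty$;*
* *(b) the CAR algebra, and hence every separable nuclear $C^*$-algebra that is not of type I;*
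* *(c) $L_{p_1}(L_{p_2}(\cdots L_{p_d}))$, for every $d$ and all $1\le p_1,\dots,p_d<\infty$;*
* *(d) the disc algebra $A(\mathbb D)$ and the predual $L_1/H^1_0$ of $H^\infty$.*

To my knowledge, (a) for $p\neq2$, (b), (d) and the general case $d\ge3$ of (c) were open. None is recorded in the recent catalogue of primary spaces [AK]. Together with Arazy's theorem, (a) settles the problem for all semifinite hyperfinite factors with separable predual. Type III factors are not treated here. The UPFP also implies that $\mathcal B(X)$ has a unique maximal ideal [AK, §2.2].

The second assertion in (b) follows from the first by Kirchberg's theorem [Ki]: every separable nuclear $C^*$-algebra not of type I is isomorphic, as a Banach space, to the CAR algebra.

**Method.** In [AA], an operator $T$ is given *shadows*, which are ultrafilter limits of averages of its diagonal blocks. Shadows predict the coefficients that later random choices will produce. One therefore builds a copy of the space while controlling both $T$ and its shadows.

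We change this in two ways. First, we make the shadow operation idempotent, as in the Galvin–Glazer proof of Hindman's theorem [HS]. At each stage, finitely many scalars then predict the whole compressed operator, and no multiplier theorem is needed. Second, we replace random signs by random unitary conjugates of $M_2$. Part (d) uses instead an analogue of the *local trace* of [AA], computed with peak functions.

## 2. Scalar compressions

Say that $X$ *has scalar compressions* if there is $K$ such that, for every $T\in\mathcal B(X)$ and $\varepsilon>0$, there are $U,V\in\mathcal B(X)$ and $c\in\mathbb C$ with
$$\|U\|\|V\|\le K,\qquad \|VU-I\|\le\varepsilon,\qquad \|VTU-cI\|\le\varepsilon .$$

**Lemma 2.** *Such a space has the UPFP. If it also contains a complemented copy of $c_0(X)$, or of $\ell_q(X)$ for some $1\le q<\infty$, then it is primary.*

*Proof.* Take $\varepsilon=1/8$. Then $VTU$ and $V(I-T)U$ lie within $1/4$ of $cI$ and $(1-c)I$ respectively. One of them therefore has an inverse of norm at most $4$, which gives the UPFP.

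Let $Y$ be the sum in question, and write $X\cong Y\oplus W$. Then $X\cong Y\oplus Y\oplus W\cong Y\oplus X\cong Y$. If the identity factors through a projection $P$, then $PX$ contains a complemented copy of $X$. Pełczyński's decomposition method gives $PX\cong X$. ∎

## 3. An idempotent shadow

Let $\mathcal A=\bigotimes_{n\ge1}M_2$ be the algebraic tensor product, with normalised trace $\tau$ and inner product $\langle x,y\rangle=\tau(y^*x)$. For finite $F\subset\mathbb N$, let $\mathcal A_F$ be the product of the factors indexed by $F$. Put $\mathcal A_n=\mathcal A_{\{1,\dots,n\}}$ and $\mathcal A_0=\mathbb C$. On any group of tensor factors, $E$ denotes the map $x\mapsto\tau(x)1$.

A *form* is a sesquilinear form on $\mathcal A$ that is bounded for the operator norm $\|\cdot\|_\infty$. Let $\mathfrak C$ be the set of linear contractions on the Banach space of forms. Topologise it by declaring that $\Psi_\alpha\to\Psi$ when $(\Psi_\alpha S)(x,y)\to(\Psi S)(x,y)$ for all $S,x,y$.

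By Tychonoff's theorem, $\mathfrak C$ is compact Hausdorff. For fixed $\Psi'$, the map $\Psi\mapsto\Psi\Psi'$ is continuous. By the Ellis–Numakura lemma [HS, Chapter 2], every nonempty closed subsemigroup of $\mathfrak C$ contains an idempotent.

**Proposition 3.** *There are $\Phi\in\mathfrak C$ with $\Phi^2=\Phi$ and a net of unital $*$-homomorphisms $\pi_\alpha:M_2\to\mathcal A_{F_\alpha}$, with $\min F_\alpha\to\infty$, such that*
$$\lim_\alpha S(x\pi_\alpha(a),y\pi_\alpha(b))=S(x,y)\langle Ea,b\rangle+\Phi S(x,y)\langle a-Ea,b\rangle \tag{1}$$
*for all forms $S$, all $x,y\in\mathcal A$ and all $a,b\in M_2$.*

*Proof.* Let $\mathcal P_F$ be the orthonormal basis of $\mathcal A_F$ consisting of tensor products of Pauli matrices and identities. Its elements are unitary. Define $\Phi_F\in\mathfrak C$ by
$$\Phi_FS(x,y)=4^{-|F|}\sum_{w\in\mathcal P_F}S(xw,yw).$$
Then $\Phi_F\Phi_G=\Phi_{F\cup G}$ for disjoint $F,G$. The map $\Psi\mapsto\Phi_F\Psi$ is continuous, because the sum is finite.

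Let $\Sigma^{(n)}$ be the closure of $\{\Phi_F:\min F>n,\ |F|>n\}$. The set $\Sigma=\bigcap_n\Sigma^{(n)}$ is nonempty and compact. Suppose that $\Psi\in\Sigma$, $\min F>n$ and $|F|>n$. Since $\Psi\in\Sigma^{(\max F)}$, we have $\Phi_F\Psi\in\Sigma^{(n)}$. Taking limits in $\Phi_F$ gives $\Sigma^{(n)}\Psi\subset\Sigma^{(n)}$. Thus $\Sigma$ is a semigroup. Let $\Phi\in\Sigma$ be an idempotent.

Fix $S,x,y,a,b$ and a nonempty finite set $F$, and put $N=2^{|F|}$. Regard $M_2$ as the first factor of $\mathcal A_F=M_N$. For Haar-distributed $u\in SU(N)$, put
$$f(u)=S(x\,uau^*,\ y\,ubu^*).$$

Under conjugation, $M_N$ is the sum of two inequivalent irreducible representations: the scalars and the traceless matrices. Apply Schur's lemma to the average of the form $(a',b')\mapsto S(xa',yb')$ on $M_N$. This gives
$$\mathbb Ef=S(x,y)\langle Ea,b\rangle+\lambda\langle a-Ea,b\rangle,\qquad \lambda=\frac1{N^2-1}\sum_{w\in\mathcal P_F\setminus\{1\}}S(xw,yw).$$
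Here $|\lambda-\Phi_FS(x,y)|\le2N^{-2}\|S\|\|x\|_\infty\|y\|_\infty$.

The function $f$ is Lipschitz for the operator norm, with constant
$$L=4\|S\|\|x\|_\infty\|y\|_\infty\|a\|_\infty\|b\|_\infty .$$
It is therefore $L$-Lipschitz for the larger, unnormalised Hilbert–Schmidt norm. The Gromov–Milman inequality ([GM]; see [AGZ, §4.4]) states that such a function satisfies
$$\mathbb P(|f-\mathbb Ef|>t)\le 4\exp(-\gamma Nt^2/L^2),$$
where $\gamma>0$ is absolute.

Now let $\alpha$ consist of an integer $n\ge1$ and finitely many quintuples $(S,x,y,a,b)$. Since $\Phi\in\Sigma$, there are arbitrarily large sets $F$ with $\min F>n$ such that $|\Phi_FS(x,y)-\Phi S(x,y)|$ is as small as we wish for all these quintuples. By a union bound, some $u$ makes every corresponding $f(u)$ lie within $1/n$ of the right side of (1). Put $\pi_\alpha(a)=uau^*$, and order the indices $\alpha$ in the natural way. ∎

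Put $v_\alpha=\pi_\alpha(\operatorname{diag}(1,-1))$. By (1), these unitaries satisfy
$$S(xv_\alpha,y)\to0,\qquad S(x,yv_\alpha)\to0,\qquad S(xv_\alpha,yv_\alpha)\to\Phi S(x,y). \tag{2}$$

## 4. The $\mathrm{II}_1$ factor and the CAR algebra

Let $X$ be the completion of $\mathcal A$ in $\|\cdot\|_p$, where $1\le p\le\infty$. Thus $X=L_p(\mathcal R)$ if $p<\infty$, and $X$ is the CAR algebra if $p=\infty$. The conditional expectations onto the $\mathcal A_n$ are contractions converging strongly to the identity. Hence the functionals $\langle\cdot,y\rangle$, $y\in\mathcal A$, separate the points of $X$.

We use two elementary facts.

**(F1)** If $D$ is a linear map on $\mathcal A_n$, then $D\otimes I$ and $D\otimes E$ are bounded on $X$. Indeed, $D$ is a finite sum of maps $x\mapsto axb$, and $I\otimes E$ is a conditional expectation. By finite dimensionality, convergence of the entries of $D$ implies norm convergence of these two operators.

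**(F2)** Call unital $*$-homomorphisms $\pi_n:M_2\to\mathcal A_{F_n}$ *successive* if $\max F_n<\min F_{n+1}$ for all $n$. They define a trace-preserving $*$-homomorphism
$$J(a_1\otimes\dots\otimes a_n)=\pi_1(a_1)\cdots\pi_n(a_n),$$
which is an isometry of $X$. Its adjoint $J^*$ for $\langle\cdot,\cdot\rangle$ maps $\mathcal A$ into $\mathcal A$. Indeed, for $y\in\mathcal A_m$, one obtains $J^*y$ by taking the conditional expectation of $y$ onto $J(\mathcal A_m)$ and applying $J^{-1}$. Thus $J^*$ is a contraction on $X$, and $J^*J=I$.

**Theorem 4.** *For every $T\in\mathcal B(X)$ and $\varepsilon>0$ there are contractions $U,V$ and a scalar $c$ such that $VU=I$ and $\|VTU-cI\|\le\varepsilon$.*

*Proof.* Put $S(x,y)=\langle Tx,y\rangle$, $\Omega=\Phi S$ and $c=\Omega(1,1)$. Idempotence gives $\Phi\Omega=\Omega$.

We shall choose a unitary $v\in\mathcal A$ and successive maps $\pi_1,\pi_2,\dots$. Once $v,\pi_1,\dots,\pi_n$ are chosen, $J$ is defined on $\mathcal A_n$. Define linear maps $S_n,\Omega_n$ on $\mathcal A_n$ by
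$$\langle S_nx,y\rangle=S(vJx,vJy),\qquad \langle\Omega_nx,y\rangle=\Omega(vJx,vJy).$$
Our prediction for the compressed operator is
$$H_n=S_n\otimes E+\Omega_n\otimes(I-E)\in\mathcal B(X).$$

By (2), both $S(v_\alpha,v_\alpha)$ and $\Omega(v_\alpha,v_\alpha)$ tend to $c$. Choose $v=v_\alpha$ so that $\|H_0-cI\|\le\varepsilon/2$.

At stage $n$, let $\pi_{n+1}$ run through the net of Proposition 3. By (1), on $\mathcal A_n\otimes M_2$ we have
$$S_{n+1}\to S_n\otimes E+\Omega_n\otimes(I-E),\qquad \Omega_{n+1}\to\Omega_n\otimes I.$$
By (F1), $H_{n+1}$ converges in operator norm to
$$S_n\otimes E\otimes E+\Omega_n\otimes\big[(I-E)\otimes E+I\otimes(I-E)\big]=H_n.$$
We may therefore choose $\pi_{n+1}$, supported after $\pi_n$, so that $\|H_{n+1}-H_n\|\le\varepsilon2^{-n-2}$.

The sequence $(H_n)$ converges in norm to an operator $H$ with $\|H-cI\|\le\varepsilon$. Put $Ux=vJx$ and $Vy=J^*(v^*y)$. For $x,y\in\mathcal A_n$,
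$$\langle H_nx,y\rangle=\langle TUx,Uy\rangle=\langle VTUx,y\rangle.$$
Hence $H=VTU$. ∎

It remains to check the second hypothesis of Lemma 2. The projections $q_n=e_{22}^{\otimes(n-1)}\otimes e_{11}$ are pairwise orthogonal, and each $q_nXq_n$ is isometric to $X$. For $p<\infty$, the map $x\mapsto\sum_n q_nxq_n$ projects onto a copy of $\ell_p(X)$.

For $p=\infty$, let $\omega$ be the product state with $\omega(e_{22})=1$ on each factor. If $x\in\mathcal A_m$ and $n>m$, then $q_nxq_n=\omega(x)q_n$. Also, $\omega$ vanishes on every $q_nXq_n$. Thus
$$x\mapsto\sum_n\big(q_nxq_n-\omega(x)q_n\big)$$
extends to a projection of norm at most $2$ onto a copy of $c_0(X)$. This proves Theorem 1(b) and the first half of (a).

## 5. The $\mathrm{II}_\infty$ factor

Now let $X=L_p(B(\ell_2)\bar\otimes\mathcal R)$, $1\le p<\infty$, with the pairing given by $\mathrm{Tr}\otimes\tau$. Finite matrices over $\mathcal A$ are dense in $X$.

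Let $\Delta$ be the triangular projection, which keeps the entries $(k,l)$ with $k\le l$. It is bounded on $X$ for $1<p<\infty$ [DDPS]. Its norm on the $N\times N$ trace class $S_1^N$ tends to infinity with $N$ [KP].

**Theorem 5.** *For every $T\in\mathcal B(X)$ and $\varepsilon>0$ there are contractions $U,V$ and scalars $c_+,c_-$ such that $VU=I$ and*
$$\|VTU-c_-I-(c_+-c_-)\Delta\|\le\varepsilon.$$
*If $p=1$, then $c_+=c_-$ and the last term is absent.*

*Proof.* **Step 1: row and column shadows.** A *label* is a pair $(i,u)$ with $i\in\mathbb N$ and $u\in\mathcal A$ unitary. Fix a free ultrafilter on $\mathbb N$ and an ultrafilter containing the tails of the net in Proposition 3. For a bounded function $f$ of a label, put
$$\operatorname{Lim}f=\lim_\alpha\lim_i\lim_\beta f(i,v_\alpha v_\beta).$$
This is a limit along an ultrafilter on the set of labels. Along it, $i\to\infty$ and $u$ eventually commutes with any given element of $\mathcal A$.

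For a bounded sequence $(G_i)$ of forms, put $\Lambda_iG_i=\Phi(\lim_i\Phi G_i)$, where the limit is pointwise. By (2),
$$\operatorname{Lim}G_i(xu,y)=\operatorname{Lim}G_i(x,yu)=0,\qquad \operatorname{Lim}G_i(xu,yu)=(\Lambda_iG_i)(x,y). \tag{3}$$
By idempotence,
$$\Phi(\Lambda_iG_i)=\Lambda_iG_i=\Lambda_i(\Phi G_i). \tag{4}$$

Define the following forms, all of norm at most $\|T\|$:
$$S_{ij,i'j'}(x,y)=\langle T(e_{ij}\otimes x),e_{i'j'}\otimes y\rangle,\qquad \Omega_{ij,i'j'}=\Phi S_{ij,i'j'},$$
$$R_{j,j'}=\Lambda_iS_{ij,ij'},\qquad C_{i,i'}=\Lambda_jS_{ij,i'j},\qquad \Theta^-=\Lambda_jR_{j,j},\qquad \Theta^+=\Lambda_iC_{i,i}.$$
The forms $\Omega,R,C,\Theta^\pm$ are fixed by $\Phi$. Put $c_\pm=\Theta^\pm(1,1)$.

**Step 2: if $p=1$, then $\Theta^+=\Theta^-$.** Fix $x,y\in\mathcal A$. For labels $\rho=(i,u)$ and $\sigma=(j,w)$, put $f(\rho,\sigma)=S_{ij,ij}(uxw,uyw)$. By (3),
$$\operatorname{Lim}_\rho\operatorname{Lim}_\sigma f=\Theta^+(x,y),\qquad \operatorname{Lim}_\sigma\operatorname{Lim}_\rho f=\Theta^-(x,y).$$

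Take labels $\rho_k=(i_k,u_k)$ and $\sigma_l=(j_l,w_l)$ for $k,l\le N$, with the $i_k$ distinct and the $j_l$ distinct. Compose $T$ with the two maps
$$(m_{kl})\mapsto\sum_{k,l} m_{kl}\,e_{i_kj_l}\otimes u_kxw_l,\qquad z\mapsto\big(\langle z,e_{i_kj_l}\otimes u_kyw_l\rangle\big)_{k,l}.$$
The result is an operator on $S_1^N$ of norm at most $\|T\|\|x\|_1\|y\|_\infty$. Averaging over sign changes of rows and columns shows that the Schur multiplier $(f(\rho_k,\sigma_l))_{k,l}$ obeys the same bound.

Apply $\operatorname{Lim}_{\rho_1}\operatorname{Lim}_{\sigma_1}\cdots\operatorname{Lim}_{\rho_N}\operatorname{Lim}_{\sigma_N}$. We find that $\Theta^+(x,y)\Delta+\Theta^-(x,y)(I-\Delta)$ is bounded on $S_1^N$ uniformly in $N$. Hence $\Theta^+(x,y)=\Theta^-(x,y)$.

**Step 3: the prediction.** We choose a row label, a column label and a tensor factor in turn, and repeat. Suppose that we have chosen row labels $(i_k,u_k)_{k\le r}$, column labels $(j_l,w_l)_{l\le s}$, and successive maps $\pi_1,\dots,\pi_n$. For $k,k'\le r$ and $l,l'\le s$, define linear maps on $\mathcal A_n$ by
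$$\begin{aligned}
\langle\hat S_{kl,k'l'}x,y\rangle&=S_{i_kj_l,\,i_{k'}j_{l'}}\big(u_kJ(x)w_l,\ u_{k'}J(y)w_{l'}\big),\\
\langle\hat R_{l,l'}x,y\rangle&=R_{j_l,j_{l'}}\big(J(x)w_l,\ J(y)w_{l'}\big),\\
\langle\hat C_{k,k'}x,y\rangle&=C_{i_k,i_{k'}}\big(u_kJ(x),\ u_{k'}J(y)\big),\\
\langle\hat\Theta^\pm x,y\rangle&=\Theta^\pm(Jx,Jy).
\end{aligned}$$
Define $\hat\Omega_{kl,k'l'}$ in the same way as $\hat S_{kl,k'l'}$. For $x\in\mathcal A$, put
$$H(e_{kl}\otimes x)=\begin{cases}
\sum_{k'\le r,\,l'\le s}e_{k'l'}\otimes\big(\hat S_{kl,k'l'}\otimes E+\hat\Omega_{kl,k'l'}\otimes(I-E)\big)x,& k\le r,\ l\le s,\\
\sum_{l'\le s}e_{kl'}\otimes(\hat R_{l,l'}\otimes I)x,& k>r,\ l\le s,\\
\sum_{k'\le r}e_{k'l}\otimes(\hat C_{k,k'}\otimes I)x,& k\le r,\ l>s,\\
e_{kl}\otimes(\hat\Theta^+\otimes I)x,& k>r,\ l>s,\ k\le l,\\
e_{kl}\otimes(\hat\Theta^-\otimes I)x,& k>r,\ l>s,\ k>l.
\end{cases}$$

This is a finite sum of compositions of left and right multiplications, a conditional expectation, and $\Delta$. When $p=1$, Step 2 merges the last two cases, so $\Delta$ is not needed. Thus $H$ is bounded. For fixed $r,s,n$, it depends norm-continuously on the finitely many entries of the hatted maps. Initially $r=s=n=0$, and $H=c_-I+(c_+-c_-)\Delta$.

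**Step 4: each choice can change $H$ arbitrarily little.**

*Adding a row, when $r=s$.* Apply $\operatorname{Lim}$ to the new row label. By (3), every hatted map with exactly one row index equal to $r+1$ tends to zero. By (3) and (4),
$$\hat S_{(r+1)l,(r+1)l'}\to\hat R_{l,l'},\qquad \hat\Omega_{(r+1)l,(r+1)l'}\to\hat R_{l,l'},\qquad \hat C_{r+1,r+1}\to\hat\Theta^+.$$
All other hatted maps are unchanged. Since $l>s$ implies $r+1\le l$, the new $H$ tends to the old one.

*Adding a column, when $r=s+1$.* Every hatted map with exactly one column index equal to $s+1$ tends to zero, and
$$\hat S_{k(s+1),k'(s+1)}\to\hat C_{k,k'},\qquad \hat\Omega_{k(s+1),k'(s+1)}\to\hat C_{k,k'},\qquad \hat R_{s+1,s+1}\to\hat\Theta^-.$$
Since $k>r$ implies $k>s+1$, the new $H$ again tends to the old one.

*Adding a tensor factor.* By (1), each new $\hat S$ tends to $\hat S\otimes E+\hat\Omega\otimes(I-E)$. Every other new hatted map tends to the corresponding old map tensored with $I$. As in Theorem 4, the new $H$ tends to the old one.

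**Step 5: the limit.** Make the choices so that $(i_k)$ and $(j_l)$ are strictly increasing, the $\pi_n$ are successive, and the $m$-th choice changes $H$ by at most $\varepsilon2^{-m}$.

The matrix $\mathbf u=\sum_k e_{i_kk}\otimes u_k$ is an isometry, and $\mathbf w=\sum_l e_{lj_l}\otimes w_l$ is a coisometry. Put
$$Uz=\mathbf u\,(\mathrm{id}\otimes J)(z)\,\mathbf w,\qquad Vz=(\mathrm{id}\otimes J^*)(\mathbf u^*z\mathbf w^*).$$
As in (F2), these are contractions with $VU=I$. For finite matrices $z,z'$ over $\mathcal A$, we have $\langle Hz,z'\rangle=\langle TUz,Uz'\rangle$ at every sufficiently late stage. Hence the norm limit of the predictions is $VTU$. ∎

For $p=1$, Theorem 5 gives scalar compressions. For $p>1$, we move everything above the diagonal, following the idea of Arazy and Lindenstrauss [AL].

Let $\theta$ be the isometric involution of $X$ that transposes $B(\ell_2)$ and every factor $M_2$. For $h=0,1$, put $\phi_h(e_{kl}\otimes x)=e_{2k-h,\,2l-h}\otimes x$. Let $\psi_h$ be the corresponding contractive corner maps, so that $\psi_h\phi_{h'}=\delta_{hh'}I$. Put
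$$U'=\phi_0\Delta+\phi_1\theta(I-\Delta),\qquad V'=\psi_0+\theta\psi_1.$$
Then $V'U'=I$ and $\Delta U'=U'$. Consequently,
$$\|V'VTUU'-c_+I\|\le\varepsilon\|U'\|\|V'\|,$$
so $X$ has scalar compressions. The projections $1\otimes q_n$ give a complemented copy of $\ell_p(X)$. Lemma 2 completes the proof of Theorem 1(a).

## 6. Mixed norms

For $d=2$, the following argument also gives a common proof of the primariness theorems of [Ca], [LMMS] and [AA].

Give $n\in\mathbb N$ the colour $\kappa(n)\in\{1,\dots,d\}$ congruent to $n$ modulo $d$. Write $G=\{-1,1\}^{\mathbb N}=G_1\times\dots\times G_d$, where $G_t$ carries the coordinates of colour $t$. We realise the space as
$$X=L_{p_1}(G_1;L_{p_2}(G_2;\cdots L_{p_d}(G_d))).$$

Let $w_F(g)=\prod_{n\in F}g_n$ be the Walsh functions. Put $\kappa(F)=\max_{n\in F}\kappa(n)$ and $\kappa(\emptyset)=0$. Let $\mathcal W$ be the Walsh polynomials, and let $\mathcal W_n$ be those depending on the first $n$ coordinates. Define forms and $\mathfrak C$ as in Section 3, with $\mathcal W$ in place of $\mathcal A$ and $\langle x,y\rangle=\int x\bar y$.

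**A chain of idempotents.** Put $\Psi_FS(x,y)=S(xw_F,yw_F)$ and
$$\Sigma_t=\bigcap_n\overline{\{\Psi_F:\min F>n,\ \kappa(F)=t\}}\qquad(1\le t\le d).$$
The argument in Proposition 3 shows that these sets are nonempty and compact, and that $\Sigma_s\Sigma_t\subset\Sigma_{\max(s,t)}$.

We choose an ordered chain of idempotents, as in [Go]. Start with $\Phi_0=I$. Given $\Phi_{t-1}$, the closed semigroup $\Sigma_t\Phi_{t-1}\subset\Sigma_t$ contains an idempotent $\Psi$, and $\Psi\Phi_{t-1}=\Psi$. Put $\Phi_t=\Phi_{t-1}\Psi\in\Sigma_t$. Then $\Phi_t^2=\Phi_t\Phi_{t-1}=\Phi_{t-1}\Phi_t=\Phi_t$. By induction,
$$\Phi_s\Phi_t=\Phi_{\max(s,t)}. \tag{5}$$

**Cross terms.** Fix $T\in\mathcal B(X)$. Put $S(x,y)=\langle Tx,y\rangle$ and $S^t=\Phi_tS$ for $0\le t\le d$. We claim that, for nonempty $F$,
$$S^t(xw_F,y)\to0\quad\text{and}\quad S^t(x,yw_F)\to0\qquad\text{as }\min F\to\infty. \tag{6}$$

Let $q=\max(2,p_1,\dots,p_d)$, so that $L_q\subset X\subset L_1$ contractively. The bound $|S(x,y)|\le\|T\|\|x\|_q\|y\|_\infty$ passes to $S^t$. Hence $S^t(\cdot,y)$ is represented by an integrable function.

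For fixed $x$, the set $\{T(xw_F)\}_F$ is relatively weakly compact in $L_1$, because $L_q$ is reflexive. It is therefore uniformly integrable, and so is $\{w_FT(xw_F)\}_F$. By the Dunford–Pettis theorem, $S^t(x,\cdot)$ is also represented by an integrable function. The Riemann–Lebesgue lemma now gives (6).

**The construction.** We choose successive nonempty sets $F_0,F_1,\dots$ with $\kappa(F_0)=d$ and $\kappa(F_n)=\kappa(n)$ for $n\ge1$. Put
$$Jx(g)=x(w_{F_1}(g),w_{F_2}(g),\dots),\qquad Ux=w_{F_0}Jx.$$
At stage $n$, define $S^t_n$ on $\mathcal W_n$ by $\langle S^t_nx,y\rangle=S^t(Ux,Uy)$, and put
$$H_n=\sum_{t=0}^dS^t_n\otimes Q_t.$$
Here $Q_t$ acts on the coordinates after $n$ and keeps the Walsh functions $w_F$ with $\kappa(F)=t$.

The map $Q_0+\dots+Q_t$ integrates out those coordinates after $n$ whose colour exceeds $t$. Every linear map on $\mathcal W_n$ is a finite sum of multiplications composed with translations. Thus $H_n$ is bounded on $X$ and depends norm-continuously on the maps $S^t_n$.

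Let $F_0$ run through a net of sets of colour $d$ with $\Psi_{F_0}\to\Phi_d$. By (5), $H_0\to cI$, where $c=S^d(1,1)$.

At stage $n$, put $k=\kappa(n+1)$. Let $F_{n+1}$ run through a net of sets of colour $k$ with $\min F_{n+1}\to\infty$ and $\Psi_{F_{n+1}}\to\Phi_k$. By (5) and (6),
$$S^t_{n+1}\to S^t_n\otimes E+S_n^{\max(t,k)}\otimes(I-E),$$
where $E$ integrates out coordinate $n+1$. Evaluating on Walsh functions shows that $H_{n+1}\to H_n$. As in Theorem 4, we can make the choices so that $(H_n)$ converges in norm to an operator within $\varepsilon$ of $cI$.

It remains to check that $J$ respects the mixed norm. The $G_t$-component of the map $g\mapsto(w_{F_n}(g))_{n\ge1}$ depends only on the variables in $G_1,\dots,G_t$. When the variables in $G_1,\dots,G_{t-1}$ are fixed, it is a measure-preserving map of $G_t$. This is because the relevant sets $F_n$ are disjoint and each contains an index of colour $t$.

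Integrating from the inside out shows that $J$ is an isometry for every mixed norm, with exponents in $[1,\infty]$. Apply this to the conjugate exponents. It follows that the adjoint $J^*$, which preserves $\mathcal W$, is a contraction on $X$.

Put $Vy=J^*(w_{F_0}y)$. Then $VU=I$, and $\langle H_nx,y\rangle=\langle VTUx,y\rangle$ for $x,y\in\mathcal W_n$. Hence $\|VTU-cI\|\le\varepsilon$. Since $X\cong\ell_{p_1}(X)$, Lemma 2 gives Theorem 1(c).

## 7. The disc algebra and $L_1/H^1_0$

Let $Z$ be $A(\mathbb D)$ or $H^\infty$, viewed on the circle $\mathbb T$ with normalised measure $m$. **When $Z=H^\infty$, all operators are required to be weak\* continuous.** They are then exactly the adjoints of operators on $L_1/H^1_0$.

For $Z=A(\mathbb D)$, an *admissible set* is a nonempty open arc. For $Z=H^\infty$, it is a measurable set $B$ with $0<m(B)<1$. Write $\|h\|_B$ for the essential supremum of $|h|$ on $B$.

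**Lemma 6.** *For every admissible $B$ and $\delta>0$ there are contractions $U,V$ on $Z$ such that $VU=I$ and*
$$\|Vh\|\le\|h\|_B+\delta\|h\|\qquad(h\in Z).$$

*Proof.* An inner function $\varphi$ with $\varphi(0)=0$ preserves $m$. Hence $C_\varphi f=f\circ\varphi$ is an isometry on both $L_1$ and $L_\infty$. Define $E_\varphi$ by
$$\int(E_\varphi h)f\,dm=\int h\,(f\circ\varphi)\,dm.$$
Both maps are weak\* continuous contractions on $L_\infty$, and $E_\varphi C_\varphi=I$. Both preserve $H^\infty$. For $E_\varphi$, this holds because $\int h\varphi^n\,dm=0$ when $h\in H^\infty$ and $n\ge1$.

Suppose first that $B$ is an arc. Choose a Fejér kernel $k$ centred in $B$ with $k\le\delta$ off $B$, and let $N$ exceed its degree. Put
$$Uf(z)=f(z^N),\qquad Vh(\zeta)=E_{z^N}(kh)(\zeta)=\frac1N\sum_{z^N=\zeta}k(z)h(z).$$
We have $\widehat{Vh}(n)=\widehat{kh}(nN)=0$ for $n<0$, and $V$ preserves continuity. Thus $V$ preserves $Z$. Moreover, $k\ge0$ and $N^{-1}\sum_{z^N=\zeta}k(z)=1$ for every $\zeta$. This gives $VU=I$, $\|V\|\le1$ and the required estimate.

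Now let $Z=H^\infty$ and let $B$ be any admissible set. Take an analytic function $F$ whose real part is the Poisson integral of $1_B$. Let $\chi$ map the strip $0<\operatorname{Re}z<1$ conformally onto $\mathbb D$, with $\chi(F(0))=0$.

Since $F\in H^2$, its boundary values are finite almost everywhere and have real part $1_B$. Thus $\varphi=\chi\circ F$ is inner. Up to a null set, $\varphi^{-1}(\Gamma)=B$, where $\Gamma$ is the arc corresponding to the line $\operatorname{Re}z=1$. Hence $\|E_\varphi h\|_\Gamma\le\|h\|_B$. If $U,V$ work for $\Gamma$, then $C_\varphi U$ and $VE_\varphi$ work for $B$. ∎

For $z\in\mathbb T$, let $p_z(\zeta)=(1+\bar z\zeta)/2$. In the next lemma, the role of the local trace of $T$ is played by the mass at $z$ of a measure representing $f\mapsto Tf(z)$. Such atomic parts are classical tools for operators on $L_1$ and $C(K)$; see [Ka, WW].

**Lemma 7.** *For every operator $T$ on $Z$ and $\eta>0$ there are an admissible set $B$, a scalar $c$ and $g\in A(\mathbb D)$ with $\|g\|\le1$ such that*
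$$\|g-1\|_B\le\eta,\qquad \|T(gf)-cf\|_B\le2\eta\|f\|\quad(f\in Z).$$

*Proof.* If $Z=A(\mathbb D)$, put $\lambda_z(f)=Tf(z)$.

If $Z=H^\infty$, fix representatives of $Tf$ for the countably many polynomials $f$ with coefficients in $\mathbb Q+i\mathbb Q$. Off one null set, which we discard, evaluation at $z$ extends to a functional $\lambda_z\in A(\mathbb D)^*$ of norm at most $\|T\|$. For every $f\in A(\mathbb D)$, we have $\lambda_z(f)=Tf(z)$ almost everywhere.

For $n\in\mathbb N$ and $c\in\mathbb Q+i\mathbb Q$, put
$$B_{n,c}=\{z:\ |\lambda_z(p_z^nf)-cf(z)|\le\eta\|f\|\text{ for all }f\in A(\mathbb D)\}.$$
Expanding $p_z^n$ and using separability shows that these sets are measurable. They are closed when $Z=A(\mathbb D)$.

They also cover all points $z$ under consideration. Indeed, let $\mu$ be a measure on $\mathbb T$ representing $\lambda_z$. Then
$$|\lambda_z(p_z^nf)-\mu(\{z\})f(z)|\le\|f\|\int_{\mathbb T\setminus\{z\}}|p_z|^n\,d|\mu|,$$
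and the integral tends to zero as $n\to\infty$.

By Baire's theorem in the first case, and countable additivity in the second, some $B_{n,c}$ contains an admissible set $B$. Shrink $B$ so that
$$\|p_z^n-p_{z'}^n\|\le\frac{\eta}{1+\|T\|}\qquad(z,z'\in B),$$
and put $g=p_{z_0}^n$ for some $z_0\in B$. Since $p_z^n(z)=1$, both estimates follow for $f\in A(\mathbb D)$.

For $f\in H^\infty$, apply the second estimate to the Fejér means of $f$. Then use the weak\* continuity of $T$ and the weak\* lower semicontinuity of $\|\cdot\|_B$. ∎

*Proof of Theorem 1(d).* Take $B,c,g$ from Lemma 7, and then $U,V$ from Lemma 6. Put $\tilde Uf=g\,Uf$. Since $VU=I$,
$$\|V\tilde U-I\|\le\eta+2\delta,\qquad \|VT\tilde U-cI\|\le2\eta+\delta(\|T\|+|c|).$$
Choose first $\eta$ and then $\delta$ small. This shows that $A(\mathbb D)$ has scalar compressions. Taking preadjoints gives the same for $L_1/H^1_0$.

The remaining hypothesis of Lemma 2 is due to Wojtaszczyk (see [Wo, III.E]). We include a short proof. Put $\eta=1/10$, and take disjoint open arcs $\Gamma_n\subset\mathbb T\setminus\{1\}$ shrinking to $1$. Let $g_n$ be a power of some $p_{z_n}$, $z_n\in\Gamma_n$, with $|g_n|\le\eta2^{-n}$ off $\Gamma_n$. Then $\sum_n|g_n|\le1+\eta$.

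Choose arcs $B_n\subset\Gamma_n$ with $\|g_n-1\|_{B_n}\le\eta$. Let $U_n,V_n$ be given by Lemma 6 for $B_n$ and $\delta=\eta2^{-n}$. Define
$$\mathbf U(f_n)_n=\sum_n g_nU_nf_n,\qquad \mathbf Vh=\big(V_n(h-h(1))\big)_n.$$
The operator $\mathbf U$ maps $c_0(A(\mathbb D))$ into $A(\mathbb D)$. By continuity of $h$ at $1$, the operator $\mathbf V$ maps $A(\mathbb D)$ into $c_0(A(\mathbb D))$.

If $\sup_n\|f_n\|\le1$ and $h=\mathbf U(f_n)_n$, then $|h(1)|\le\eta$ and $\|h-U_nf_n\|_{B_n}\le2\eta$. Therefore $\|\mathbf V\mathbf U-I\|\le6\eta<1$. Hence $A(\mathbb D)$ contains a complemented copy of $c_0(A(\mathbb D))$.

For $H^\infty$, use the same formula for $\mathbf U$ on $\ell_\infty(H^\infty)$, and put $\mathbf Vh=(V_nh)_n$. Both maps are weak\* continuous. For $\mathbf U$, this follows from $\sum_n\|g_n\psi\|_1\le(1+\eta)\|\psi\|_1$ for $\psi\in L_1$. Again $\|\mathbf V\mathbf U-I\|<1$. Taking preadjoints gives a complemented copy of $\ell_1(L_1/H^1_0)$ in $L_1/H^1_0$. Lemma 2 completes the proof. ∎
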